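\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}

\title[Generic smoothness via the Deligne-Illusie class]{Generic smoothness in positive characteristic via the Deligne-Illusie class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a smooth projective variety of general type in characteristic $p$. We show that every $W_2$-liftable morphism from a smooth proper variety onto $B$ has smooth generic fiber, as soon as $p$ exceeds an explicit bound which depends on $B$ alone. In particular, a variety of general type over a number field has a finite set of primes outside which good reduction passes from any total space over its integral model to the generic fiber. For a fibration over a curve of genus $\geq 2$, generic smoothness holds for every $p$, and only the total space has to lift. The main point is that the top exterior power of the Deligne-Illusie class of $B$ survives on every proper cover of $B$. This also gives a short algebraic proof of the theorem of Popa-Schnell on zeros of one-forms, with nef coefficients allowed.
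\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $W_2$ is its ring of Witt vectors of length two, and $F$ is the absolute Frobenius. A morphism $f:X\to B$ of smooth $k$-varieties is \emph{$W_2$-liftable} if it is the reduction of a morphism $\tilde f:\tilde X\to\tilde B$ of smooth $W_2$-schemes. It is \emph{generically smooth} if it is smooth over a dense open subset of $B$. Several theorems of complex geometry which fail over $k$ are restored by a lifting to $W_2$. The model for all such results is the following

\begin{theorem}[Corollaires 2.4, 2.8 \cite{DI}]\label{DI}
Let $X$ be a smooth projective $W_2$-liftable variety. Its Hodge to de Rham spectral sequence satisfies $E_1^{ij}=E_\infty^{ij}$ for $i+j<p$. For $L$ ample, $H^j(X,\Omega^i_X\otimes L^{-1})=0$ for $i+j<\min(\dim X,p)$.
\end{theorem}

Its proof rests on a \v{C}ech cocycle which compares local liftings of Frobenius. Lan, Sheng and Zuo \cite{LSZ} showed that the exponential of this cocycle produces the inverse Cartier transform of Ogus-Vologodsky \cite{OV}. Through that transform, Langer \cite{La} added the Bogomolov inequality for Higgs sheaves and the Miyaoka-Yau inequality for surfaces to the list.

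A more elementary theorem which fails over $k$ is that of Bertini-Sard: a morphism of smooth projective varieties with connected fibers may have all its fibers singular. This failure underlies Raynaud's counterexample to Kodaira vanishing \cite{Ra78} and the counterexamples to Iitaka's conjecture in \cite{CEKZ}. A lifting does not cure it in general, as multiplication by $p$ on an abelian scheme already shows (see also Example \ref{example}). Our main result says that a lifting does cure it when the base is of general type and $p$ is not too small.

\begin{theorem}\label{main}
Let $B$ be a smooth projective $k$-variety of dimension $r\geq 1$ with canonical divisor $K$. Let $H$ be a nef divisor, $m\geq 1$ an integer and $\ell>0$ a rational number such that
\begin{itemize}
\item[(a)] there are $s_0,\dots,s_r\in H^0(B,\sO(H))$ with $d(s_1/s_0)\wedge\cdots\wedge d(s_r/s_0)\neq0$;
\item[(b)] $|mK-H|\neq\emptyset$, and $\ell H-K$ is nef;
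\item[(c)] $p\geq 3rm\,\big((m+1)\ell+r+1\big)$.
\end{itemize}
Then every $W_2$-liftable morphism from a smooth proper variety $X$ to $B$ is generically smooth.
\end{theorem}

Data satisfying (a) and (b) exist exactly when $B$ is of general type, and then $H$ may be any very ample divisor. If $K$ is nef and $|mK|$ defines a separable generically finite map, one may take $H=mK$ and $\ell=1/m$, so that (c) reads
$$
p\geq 3r\big((r+2)m+1\big).
$$
Thus $p\geq 3r(r+3)$ suffices when $K$ is very ample. For a minimal surface of general type $p\geq127$ suffices, because $|5K|$ is birational \cite{Ek}.

The bound does not involve $X$. In contrast with Theorem \ref{DI}, the dimension of $X$ may be much larger than $p$. A single morphism in characteristic zero obviously stays generically smooth modulo almost all primes. The theorem makes the exceptional primes independent of the morphism:

\begin{corollary}\label{arithmetic}
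Let $B$ be a smooth projective geometrically connected variety of general type over a number field. There are a finite set $S$ of primes and a smooth projective model $\sB$ over the $S$-integers with the following property. For every $v\notin S$ and every smooth proper $\sO_v$-scheme $\sX$, every $\sO_v$-morphism $\sX\to\sB_{\sO_v}$ is smooth over a neighborhood of the generic point of the special fiber of $\sB_{\sO_v}$.
\end{corollary}

Over a curve, both the bound on $p$ and the lifting of the morphism can be dropped.

\begin{theorem}\label{curves}
Let $p$ be any prime and $X$ a smooth projective $W_2$-liftable variety. Every morphism $f:X\to B$ onto a smooth projective curve of genus $\geq2$ with $f_*\sO_X=\sO_B$ is generically smooth.
\end{theorem}

\begin{remark}
For $r\geq 2$ we do not know whether (c) can be weakened to $p>r$, nor whether the lifting of $f$ can be dispensed with when $f_*\sO_X=\sO_B$. If in addition $R^1f_*\sO_X=0$, then a lifting $\tilde X$ does induce a lifting of $f$, with $\sO_{\tilde B}=f_*\sO_{\tilde X}$.
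\end{remark}

Theorem \ref{main} follows from a property of the base, Theorem \ref{key}: the $r$-th exterior power of its Deligne-Illusie class is not killed by any proper cover. For $r=1$ this property goes back to Raynaud's observation that Frobenius does not lift on a curve of genus $\geq2$ \cite{Ra83}, and to Buium's theorem that the first $p$-jet space of such a curve is affine modulo $p$ \cite{Bu}. In higher dimension the closest earlier results known to us are those of Hara \cite{Ha} and Mehta-Srinivas \cite{MS}, who used the Deligne-Illusie decomposition to prove injectivity of Frobenius on top cohomology groups. We also use the idea, due to Hochster and Huneke, that the discriminant or Jacobian of a separable projection is a test element \cite{HH}. Related to Theorem \ref{curves}, van Dobben de Bruyn \cite{vD} has studied the lifting of irrational pencils along a lifting of $X$ to characteristic zero.

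We prove Theorem \ref{key} in \S2. The results above are proved in \S3, together with consequences for weak positivity and for uniruled surfaces. In \S4 we record a by-product over $\C$, an algebraic proof of theorems of Popa-Schnell \cite{PS} and Viehweg-Zuo \cite{VZ} on varieties of general type, in a more general form.

\section{The top Deligne-Illusie class}

\subsection{Deligne-Illusie's cocycle}
Let $X$ be a smooth variety with a lifting $\tilde X$. Cover $\tilde X$ by affine open subsets $\tilde U_\alpha$ with Frobenius liftings $\tilde F_\alpha$, and set
$$
\zeta_\alpha=\frac{d\tilde F_\alpha}{p}\in\Gamma(U_\alpha,\Omega^1_X\otimes F^*T_X),\qquad
h_{\alpha\beta}=\frac{\tilde F_\beta^*-\tilde F_\alpha^*}{p}\in\Gamma(U_{\alpha\beta},F^*T_X).
$$
A Frobenius pullback always carries its canonical connection $\nabla$. By \cite{DI} (see also \S2 of \cite{LSZ}),
$$
\nabla\zeta_\alpha=0,\qquad \zeta_\beta-\zeta_\alpha=\nabla h_{\alpha\beta},\qquad h_{\alpha\beta}+h_{\beta\gamma}=h_{\alpha\gamma},
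$$
and $\zeta_\alpha$ induces the inverse Cartier isomorphism. So we obtain classes
$$
\delta_X=[(h_{\alpha\beta},\zeta_\alpha)]\in\HH^1(X,\Omega^\bullet_X\otimes F^*T_X),\qquad
\kappa_X=[(h_{\alpha\beta})]\in H^1(X,F^*T_X).
$$
In the description of \cite{LSZ}, $\kappa_X$ is up to sign the extension class of the inverse Cartier transform of the Higgs bundle $\Omega^1_X\oplus\sO_X$ with its tautological Higgs field.

We regard $\Omega_X^\bullet\otimes F^*\bigwedge T_X$ as a sheaf of differential graded algebras, graded by the degree of forms, with product $(\eta\otimes u)(\eta'\otimes u')=(\eta\wedge\eta')\otimes(u\wedge u')$. Cup product gives classes
$$
\delta_X^j\in\HH^j(X,\Omega_X^\bullet\otimes F^*\textstyle\bigwedge^jT_X),\qquad \kappa_X^j\in H^j(X,F^*\textstyle\bigwedge^jT_X),
$$
and the projection $\Omega^\bullet_X\to\sO_X$ maps the first to the second.

\begin{lemma}\label{basic}
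\begin{itemize}
\item[(i)] If $\tilde f:\tilde X\to\tilde B$ lifts $f$, then $f^*\kappa_B^j$ is the image of $\kappa^j_X$ under $F^*\bigwedge^j df:F^*\bigwedge^jT_X\to F^*f^*\bigwedge^jT_B$.
\item[(ii)] If $\dim B=r<p$, then $\delta_B^r$ is nonzero at the generic point of $B$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) It is enough to treat $j=1$. Choose the coverings so that $\tilde f(\tilde U_\alpha)\subset\tilde V_\alpha$, where $\tilde V_\alpha\subset \tilde B$ has a Frobenius lifting $\tilde G_\alpha$. The morphisms $\tilde f\tilde F_\alpha$ and $\tilde G_\alpha\tilde f$ agree modulo $p$. So they differ by $pu_\alpha$ for some $u_\alpha\in\Gamma(U_\alpha,F^*f^*T_B)$, and then
$$
(F^*df)(h^X_{\alpha\beta})-f^*h^B_{\alpha\beta}=u_\beta-u_\alpha .
$$

(ii) On a small affine open subset with \'etale coordinates $z_1,\dots,z_r$, the class $\delta_B$ is represented by $\sum_i z_i^{p-1}dz_i\otimes F^*\partial_{z_i}$. Its $r$-th power is
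$$
r!\,(z_1\cdots z_r)^{p-1}dz_1\wedge\cdots\wedge dz_r\otimes F^*(\partial_{z_1}\wedge\cdots\wedge\partial_{z_r}).
$$
The second factor is a horizontal generator. The first is not exact over $k(B)$, because the Cartier operator sends it to $r!\,dz_1\wedge\cdots\wedge dz_r\ne0$.
\end{proof}

\subsection{The Jacobian divisor}\label{jacobian}
In this subsection $B$ is a smooth projective variety of dimension $r\geq1$. No lifting is needed.

\begin{lemma}\label{cover}
Let $g:\Sigma\to B$ be a proper surjective morphism of schemes. There is an effective divisor $D$ on $B$ such that, for every line bundle $M$ and every $j$, the kernel of $g^*:H^j(B,M)\to H^j(\Sigma,g^*M)$ maps to zero in $H^j(B,M(D))$.
\end{lemma}

\begin{proof}
The complex $Rg_*\sO_\Sigma$ is perfect, and the constant sheaf $k(B)$ is the filtered union of the sheaves $\sO(D)$. Hence, with $\eta$ the generic point of $B$,
$$
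\varinjlim_D\Hom(Rg_*\sO_\Sigma,\sO(D))=\Hom_{k(B)}\big(H^0(\Sigma_\eta,\sO),k(B)\big).
$$
As $\Sigma_\eta\neq\emptyset$, the right side contains a functional sending $1$ to $1$. So for some $D$ the inclusion $\sO_B\to\sO(D)$ factors through $Rg_*\sO_\Sigma$ in the derived category. Now tensor with $M$ and take cohomology.
\end{proof}

The divisor $D$ depends on $\Sigma$. Frobenius allows us to replace it by a divisor which does not. Let $s_0,\dots,s_r$ be sections of a line bundle $\sO(H)$ as in Theorem \ref{main} (a). Put
$$
t_i=s_i/s_0,\qquad dt=dt_1\wedge\cdots\wedge dt_r,\qquad S=\Div(s_0).
$$
For $I\subset\{1,\dots,r\}$ write $dt_I$ for the corresponding wedge product. Locally $dt_i=(ds_i-t_i\,ds_0)/s_0$, so $dt_I$ has poles bounded by $(|I|+1)S$. In particular the \emph{Jacobian divisor}
$$
Z:=\Div(dt)+(r+1)S\ \sim\ K+(r+1)H
$$
is effective. The next lemma is a projective form of the test element theorem of \cite{HH}.

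\begin{lemma}\label{test}
Let $M$ be a line bundle on $B$. A class $x\in H^j(B,M)$ maps to zero in $H^j(B,M(Z))$ in each of the following cases:
\begin{itemize}
\item[(i)] $g^*x=0$ for some proper surjective morphism $g:\Sigma\to B$;
\item[(ii)] $M^{-1}$ is nef and big, and $j<r$.
\end{itemize}
\end{lemma}

\begin{proof}
{\itshape Step 1: A factorization.} We claim that for any effective divisor $D$ and all large $q=p^e$, the inclusion $\sO_B\to\sO(Z)$ factors as
\begin{equation}\label{factor}
\sO_B\longrightarrow F^e_*\sO(D)\stackrel{\phi}{\longrightarrow}\sO(Z),
\end{equation}
where the first map is the $q$-th power and $\phi$ is $\sO_B$-linear.

On a prime divisor of $B$, either all the $s_i$ vanish, or they define a rational map to $\PP^r$ with image of dimension $<r$. So there is a nonzero homogeneous polynomial $N(x_0,\dots,x_r)$ with $\Div N(s_0,\dots,s_r)\geq D$. Scale $N$ so that some monomial $x^\beta$ has coefficient $1$. For $q>\deg N$ put
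$$
P=N\cdot\prod_{i=0}^r x_i^{\,q-1-\beta_i}.
$$
It has degree $(q-1)(r+1)$, and the coefficient of $(x_0\cdots x_r)^{q-1}$ in it is $1$. Let $C$ be the Cartier operator on rational $r$-forms, and define $\phi$ on $k(B)$ by
$$
\phi(u)\,dt=C^e\big(u\,P(1,t_1,\dots,t_r)\,dt\big).
$$
Then $\phi(v^qu)=v\phi(u)$. If $u$ is a local section of $\sO(D)$, the form $uP(1,t)\,dt$ has poles bounded by $q(r+1)S$. Since $C$ preserves regular forms, $\phi(u)\,dt$ has poles bounded by $(r+1)S$. That is, $\phi(u)$ is a section of $\sO(Z)$.

Finally, $C^e(t^\alpha dt)=0$ unless every $\alpha_i\equiv-1$ modulo $q$. For $|\alpha|\leq(q-1)(r+1)$ this leaves only $\alpha=(q-1,\dots,q-1)$, where $C^e(t^\alpha dt)=dt$. Hence $\phi(1)=1$, and the claim follows.

By \eqref{factor} and the projection formula, it is now enough to find one divisor $D$ such that $F^{e*}x$ maps to zero in $H^j(B,M^q(D))$ for all large $q$.\\

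{\itshape Step 2: The two cases.} In case (i), all the classes $F^{e*}x$ vanish on $\Sigma$, so the divisor of Lemma \ref{cover} works.

In case (ii) we use Fujita's vanishing theorem \cite{Fu}, which holds in every characteristic. It gives an ample line bundle $A$ with $H^i(B,\omega_B\otimes A\otimes L)=0$ for all $i>0$ and all nef $L$. Since $M^{-1}$ is big, $M^{-n}\cong A(D)$ for some $n>0$ and some effective $D$. For $q\geq n$ the group $H^j(B,M^q(D))$ is dual to $H^{r-j}(B,\omega_B\otimes A\otimes M^{n-q})=0$.
\end{proof}

\subsection{Nonvanishing}
Fix a canonical divisor $K$ on $B$. Then $F^*\bigwedge^rT_B$ becomes the subsheaf $\sO(-pK)$ of $k(B)$, and its canonical connection becomes the usual differential $d$.

\begin{theorem}\label{key}
Let $B,H,m,\ell$ satisfy {\rm (a), (b), (c)} of Theorem \ref{main}, and let $\tilde B$ be any lifting of $B$. Let $E\in|mK-H|$ and $n=\lceil p/m\rceil$. Denote by $x$ the image of $\kappa_B^r$ in $H^r(B,\sO(-pK+nE))$. Then $g^*x\neq0$ for every proper surjective morphism $g:\Sigma\to B$. In particular $g^*\kappa_B^r\neq0$.
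\end{theorem}

\begin{proof}
Suppose that $g^*x=0$. We shall show that $\delta_B^r$ vanishes at the generic point. This contradicts Lemma \ref{basic} (ii), because (c) implies $p>r$. With the notation of \S\ref{jacobian}, put
$$
D_0=-pK+nE,\qquad G=Z+S+E.
$$

{\itshape Step 1: Sheaves of forms with poles.} For $j\geq0$, the divisor $D_0+jG$ differs from a multiple of $p$ by a divisor supported on $G$. Therefore
\begin{equation}\label{pole}
d\big(\Omega^a_B(D_0+jG)\big)\subset\Omega_B^{a+1}(D_0+(j+1)G).
\end{equation}
For $1\leq a\leq r$ let $\Lambda^a=\bigoplus_{|I|=a}\sO(Z-aS)\,dt_I$, a subsheaf of the sheaf of rational $a$-forms. Then
\begin{equation}\label{sandwich}
\Omega^a_B\subset\Lambda^a\subset\Omega_B^a(G).
\end{equation}
The second inclusion holds because the poles of $dt_I$ are bounded by $(a+1)S$. For the first, let $\eta=\sum u_I\,dt_I$ be a regular form on an open subset, and let $I^c$ be the complement of $I$. The poles of $u_I\,dt=\pm\eta\wedge dt_{I^c}$ are bounded by $(r-a+1)S$, which says that $\Div(u_I)+Z-aS\geq0$ there.\\

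{\itshape Step 2: Positivity.} The sheaf $\Lambda^a(D_0+(3a-1)G)$ is a direct sum of copies of one line bundle $M_a$. We claim that $M_a^{-1}$ is nef and big for $1\leq a\leq r$. We have
$$
D_0\sim(nm-p)K-nH,\qquad G\sim(m+1)K+(r+1)H.
$$
So $M_a^{-1}\cong\sO(wH-uK)$, where
$$
u=nm-p+(3a-1)(m+1)+1,\qquad w=n-3a(r+1)+a.
$$
Since $0\leq nm-p<m$, we have $0<u<3r(m+1)$. By (c),
$$
w-u\ell\ \geq\ \frac pm-3r(r+1)-3r(m+1)\ell+a\ >\ 0.
$$
The divisor $H$ is nef, and it is big by (a). The claim follows from
$$
wH-uK=u(\ell H-K)+(w-u\ell)H.
$$

{\itshape Step 3: Removing the components of $\delta^r_B$.} Fix a finite covering $\sU$ of $B$ by nonempty affine open subsets, with \v{C}ech differential $\partial$. The total complex of $C^\bullet(\sU,\Omega^\bullet_{k(B)})$ computes the de Rham cohomology of $k(B)$. In it, the germ of $\delta_B^r$ is represented by a cocycle
$$
y=(y_0,\dots,y_r),\qquad y_a\in C^{r-a}(\sU,\Omega^a_B(-pK)),
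$$
where $y_0$ represents $\kappa_B^r$. We show by induction on $a=1,\dots,r$ that $y$ is cohomologous to a cocycle
\begin{equation}\label{reduced}
(0,\dots,0,y'_a,y_{a+1},\dots,y_r),\qquad y_a'\in C^{r-a}\big(\sU,\Omega^a_B(D_0+(3a-1)G)\big).
\end{equation}

By our assumption and Lemma \ref{test} (i), $y_0=\partial v$ for some $v\in C^{r-1}(\sU,\sO(D_0+Z))$. Subtract the total differential of $v$ from $y$. By \eqref{pole} we obtain \eqref{reduced} for $a=1$.

Assume \eqref{reduced} for some $a<r$. Then $\partial y_a'=0$, and by \eqref{sandwich} $y_a'$ has values in a direct sum of copies of $M_a$. By Step 2 and Lemma \ref{test} (ii), $y_a'=\partial v$ for a cochain $v$ with values in
$$
\Lambda^a(D_0+(3a-1)G+Z)\subset\Omega_B^a(D_0+(3a+1)G).
$$
By \eqref{pole}, $dv$ has values in $\Omega_B^{a+1}(D_0+(3a+2)G)$. Subtracting the total differential of $v$ gives \eqref{reduced} for $a+1$.

For $a=r$, the cocycle $y_r'$ is a global section of $M_r$. It is zero because $M_r^{-1}$ is big. So $y$ is a coboundary, which is the contradiction we wanted.
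\end{proof}

\section{Generic smoothness}

\subsection{Bases of general type}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tilde f:\tilde X\to\tilde B$ lift $f$, and let $\Sigma\subset X$ be the zero scheme of
$$
\textstyle\bigwedge^rdf:\bigwedge^rT_X\to f^*\bigwedge^rT_B.
$$
The morphism $f$ is smooth exactly outside $\Sigma$. By Lemma \ref{basic} (i), $f^*\kappa_B^r$ is the image of $\kappa_X^r$ under a map of vector bundles whose restriction to $\Sigma$ is zero. So $\kappa_B^r$ pulls back to zero on $\Sigma$. As $\Sigma$ is proper, Theorem \ref{key} shows that the closed subset $f(\Sigma)$ is not all of $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{arithmetic}]
Over the number field, choose a very ample $H$, an integer $m$ with $|mK-H|\neq\emptyset$, and an integer $\ell>0$ with $\ell H-K$ ample. These data spread out to a smooth projective model $\sB$ over some ring of $S$-integers, so that (a) and (b) hold on all geometric fibers. Enlarge $S$ by the absolutely ramified primes and by the primes whose residue characteristic violates (c).

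For $v\notin S$, the ring $\sO_v$ is the Witt ring of its residue field. So the geometric special fiber of $\sX\to\sB_{\sO_v}$ is $W_2$-liftable, and Theorem \ref{main} applies to each connected component of the source. A morphism of smooth $\sO_v$-schemes is smooth at a point of the special fiber if its special fiber is. The image of the nonsmooth locus is therefore a closed subset which misses the generic point of the special fiber.
\end{proof}

\subsection{Irrational pencils}
Without a lifting of $f$ we work with the class $\kappa_X$ alone. The use of a line subsheaf of $\Omega^1_X$ as a rank two Higgs bundle follows \cite{La}, and the use of closedness in Step 2 is the classical argument of Castelnuovo-de Franchis and Bogomolov.

\begin{proof}[Proof of Theorem \ref{curves}]
Let $b\geq2$ be the genus of $B$ and $X_\eta$ the generic fiber. The field $k(B)=H^0(X_\eta,\sO)$ is algebraically closed in $k(X)$, so $df:f^*\omega_B\to\Omega^1_X$ is nonzero. Suppose that $df$ has a zero on $X_\eta$.\\

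{\itshape Step 1: A maximal form.} Consider pairs $(L,\omega)$, where $L$ is a line bundle on $B$ and $\omega:f^*L\to\Omega^1_X$ is a nonzero map which is generically proportional to $df$. The degrees of line subsheaves of $\Omega^1_X$ with respect to a polarization are bounded above, hence so is $\deg L$. Choose a pair with $\deg L$ maximal. Then $\deg L\geq2b-2$.

The zero scheme $\Sigma$ of $\omega$ surjects onto $B$. Otherwise $\omega$ would generate a subbundle on $X_\eta$, and $df$ would be its multiple by a nonzero element of $H^0(X_\eta,\sO)=k(B)$. Then $df$ would have no zero on $X_\eta$.\\

{\itshape Step 2: Vanishing.} Put $M=L^p$. We claim that for every $q=p^e$ with $e\geq0$,
\begin{equation}\label{noforms}
H^0(X,\Omega^1_X\otimes f^*M^{-q})=0.
\end{equation}
We have $\deg M^q\geq4b-4\geq2b$. So $H^1(B,M^q(-2z))=0$ for a general point $z$, and $M^q$ has sections $s$ and $ts$ with $t\in k(B)$ and $dt\neq0$. Let $\eta:f^*M^q\to\Omega_X^1$ be nonzero. By Theorem \ref{DI} the global forms $\eta(s)$ and $t\eta(s)$ are closed, whence $dt\wedge\eta(s)=0$. So $\eta$ is generically proportional to $df$. This contradicts the maximality of $\deg L$.\\

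{\itshape Step 3: A class which Frobenius does not kill.} The transpose of $\omega$ gives a horizontal map $F^*T_X\to f^*M^{-1}$. Let
$$
y\in\HH^1(X,\Omega_X^\bullet\otimes f^*M^{-1}),\qquad x\in H^1(X,f^*M^{-1})
$$
be the images of $\delta_X$ and $\kappa_X$. Clearly $x|_\Sigma=0$. Locally $y$ is the image of $\omega$ under the inverse Cartier isomorphism, so $y\neq0$. By \eqref{noforms}, $x\neq0$.

Represent $x$ by a cocycle $(x_{\alpha\beta})$ on an affine covering, and let $x^q\in H^1(X,f^*M^{-q})$ be the class of $(x^q_{\alpha\beta})$. Suppose that $x_{\alpha\beta}^{pq}=u_\beta-u_\alpha$. The forms $\nabla u_\alpha$ glue, so they vanish by \eqref{noforms}. Hence $u_\alpha=v_\alpha^p$ for local sections $v_\alpha$ of $f^*M^{-q}$, and $x^q_{\alpha\beta}=v_\beta-v_\alpha$. By induction, $x^q\neq0$ for all $q$.\\

{\itshape Step 4: Frobenius kills $x$.} Consider the Leray sequence
$$
0\to H^1(B,M^{-q})\to H^1(X,f^*M^{-q})\to H^0(B,R^1f_*\sO_X\otimes M^{-q})
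$$
and its twists. For large $q$ the last group consists of torsion sections. Choose an effective divisor $D_1$ on $B$ whose equation kills the torsion of $R^1f_*\sO_X$. Then the image of $x^q$ in $H^1(X,f^*(M^{-q}(D_1)))$ is the pullback of a class on $B$, and this class vanishes on $\Sigma$. By Lemma \ref{cover} there is a divisor $D\geq D_1$, independent of $q$, such that for all large $q$
$$
x^q_{\alpha\beta}=u^{(q)}_\beta-u^{(q)}_\alpha,\qquad u_\alpha^{(q)}\in\Gamma\big(U_\alpha,f^*(M^{-q}(D))\big).
$$
Fix such a $q$ with $q\deg M>\deg D$. For every $j$, the differences $(u_\alpha^{(q)})^{p^j}-u_\alpha^{(qp^j)}$ glue to a global section of $f^*(M^{-q}(D))^{p^j}$, which must be zero. Thus all the powers $(u_\alpha^{(q)})^{p^j}$ have poles bounded by $f^*D$. It follows that $u_\alpha^{(q)}$ has no poles. So $x^q=0$, contradicting Step 3.
\end{proof}

\subsection{Consequences and examples}
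Ejiri's weak positivity theorem (Theorem 1.1 \cite{Ej}) contains the following statement. If $f:X\to B$ is a surjective morphism of smooth projective $k$-varieties whose geometric generic fiber is smooth and connected with ample canonical bundle, then $f_*\omega_{X/B}^j$ is weakly positive for all large $j$. For liftable fibrations the smoothness hypothesis is now automatic.

\begin{corollary}
Let $f:X\to B$ be as in Theorem \ref{main} or Theorem \ref{curves}, with $X$ projective and $f_*\sO_X=\sO_B$. If $K_X$ is ample on the generic fiber, then $f_*\omega_{X/B}^j$ is weakly positive for all large $j$. \qed
\end{corollary}

Surfaces of general type in characteristic zero can have uniruled good reduction. The Fermat surface of degree $p+1$, for $p\geq5$, is the classical example. At an unramified prime this cannot happen when the irregularity is at least two.

\begin{corollary}
Let $X$ be a smooth projective $W_2$-liftable surface whose Albanese variety has dimension $\geq2$. If $X$ is uniruled, then it is birationally ruled.
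\end{corollary}

\begin{proof}
The Albanese map contracts the rational curves which cover $X$, so its image is a curve. Let $f:X\to B$ be its Stein factorization. The Jacobian of $B$ surjects onto the Albanese variety, so $B$ has genus $\geq2$. By Theorem \ref{curves} a general fiber is smooth and connected. It contains a rational curve, hence it is $\PP^1$. The result follows from Tsen's theorem.
\end{proof}

\begin{example}\label{example}
Raynaud's surfaces \cite{Ra78} are fibered in cuspidal curves over a curve of genus $\geq2$. So the lifting is needed in Theorem \ref{curves}.

The hypothesis on the base is needed too, even when the fibers are connected and everything lifts to $W(k)$. Let $p\geq3$, let $B$ be an ordinary elliptic curve and $L$ a line bundle of order $p$. Both $L$ and a trivialization of $L^p$ lift to the canonical lifting of $B$. In the $\PP^2$-bundle of lines in $L\oplus\sO\oplus\sO$, with coordinates $(x,y,z)$, define $X$ by
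$$
x^p=y^p+y^{p-1}z+z^p .
$$
In a local frame of $L$ the left side is $u\,x^p$, where $u$ is a unit on an open subset of $B$. The forms $du/u$ glue to a global form on $B$. It is nonzero because $L$ is nontrivial, so it vanishes nowhere. Where $y\neq0$, the derivative of the equation with respect to $z$ is nonzero. Where $y=0$, we have $x\neq0$ and the derivative along $B$ is nonzero. So $X$ is smooth, and the same equation lifts $X\to B$ to $W(k)$. Every fiber is singular at its point with $y=0$.
\end{example}

\section{Zeros of one-forms}

As in \cite{DI}, a statement about liftable varieties has a consequence over $\C$.

\begin{corollary}\label{complex}
Let $Y$ be a smooth complex projective variety of general type, and $g:\Sigma\to Y$ a surjective morphism from a projective variety. Then $g^*T_Y$ has no nef locally free quotient of positive rank.
\end{corollary}

Taking $\Sigma=Y$, we see that every section of $\Omega^1_Y\otimes L$ has a zero when $L$ is nef. We also see that $Y$ has no smooth morphism onto a positive dimensional variety with nef tangent bundle. The case $L=\sO_Y$ is the theorem of Popa-Schnell \cite{PS}, and the case of morphisms to curves is due to Viehweg-Zuo \cite{VZ}. Their proofs use complex Hodge theory.

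\begin{proof}
Put $r=\dim Y$, and suppose that $Q$ is such a quotient.\\

{\itshape Step 1: Choices over $\C$.} Replace $\Sigma$ by a resolution of an $r$-dimensional subvariety of $\PP(Q)$ which dominates $Y$. Then there is an exact sequence of vector bundles
$$
0\to V\to g^*T_Y\to L\to0,
$$
where $L$ is a nef line bundle and $V$ has rank $r-1$. Let $A$ be an effective ample divisor on $\Sigma$. Since $\dim g(A)<r$, there is an effective divisor $D$ on $Y$ with $g^*D\geq A$. Choose a very ample $H$ on $Y$. As $K_Y$ is big, there are $m$ and $E\in|mK_Y-H|$ with $E\geq D$. Choose $\ell>0$ with $\ell H-K_Y$ ample. Finally, note that $L^{rm}(A)$ is ample.\\

{\itshape Step 2: Reduction modulo $p$.} Spread out these data over a subring $R\subset\C$ which is smooth and of finite type over $\Z$. We keep smoothness, geometric connectedness, the surjectivity of $g$, the exact sequence, and the conditions of (very) ampleness and effectivity. The nefness of $L$ is no longer needed. By Serre vanishing and base change there is $j_0$ such that, on every geometric fiber,
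\begin{equation}\label{serre}
H^1\big(\Sigma,L^{rmj+i}(jA)\big)=0\qquad\text{for } j\geq j_0,\ 0\leq i<rm.
\end{equation}
Take a closed point of $\operatorname{Spec}R$ whose characteristic $p$ satisfies (c) of Theorem \ref{main} and $j:=\lfloor p/(rm)\rfloor\geq j_0$. Pass to the geometric fiber there, keeping the notation. Since $R$ is smooth over $\Z$, the variety $Y$ lifts to $W_2$.\\

{\itshape Step 3: The top class dies on $\Sigma$.} Let $\kappa'$ be the image of $g^*\kappa_Y$ in $H^1(\Sigma,(F^*g^*T_Y)(jA))$. By \eqref{serre}, $H^1(\Sigma,L^p(jA))=0$. So $\kappa'$ comes from $H^1(\Sigma,(F^*V)(jA))$. As $\bigwedge^rV=0$, its $r$-th power vanishes. In other words, $g^*\kappa_Y^r$ maps to zero in
$$
H^r\big(\Sigma,g^*\sO(-pK_Y)\otimes\sO(rjA)\big).
$$
But $rjA\leq\lceil p/m\rceil\,g^*E$. This contradicts Theorem \ref{key}.
\end{proof}

\end{document}
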